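\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{ques}[prop]{Question}
\newcommand{\dist}{\operatorname{dist}}

\title[Minimal surfaces in complete 3-manifolds]{Every complete 3-manifold contains\\ a complete embedded minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A noncompact Riemannian manifold need not contain an area-minimizing surface, because solutions of variational problems on larger and larger scales can drift off to infinity. By a conjecture of R.~Schoen, proved by O.~Chodosh and M.~Eichmair, positive mass forces this drift in asymptotically flat 3-manifolds with nonnegative scalar curvature. We show that every complete Riemannian 3-manifold nevertheless contains a complete embedded minimal surface that is properly embedded or stable. Nothing is assumed about curvature, topology, or behavior at infinity. If the manifold is orientable and has no such surface that is stable or of finite area, then any three points lie on a properly embedded minimal surface of genus zero. This applies to all complete noncompact 3-manifolds with positive Ricci curvature.
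\end{abstract}
\maketitle

\section{Introduction}

In what follows, $(M,g)$ denotes a connected complete Riemannian 3-manifold without boundary.

A conjecture of R.~Schoen, confirmed by O.~Chodosh and M.~Eichmair \cite[Theorem 1.6]{CCE}, asserts that flat $\mathbb{R}^3$ is the only asymptotically flat $(M,g)$ with nonnegative scalar curvature that contains a noncompact area-minimizing boundary. M.~Eichmair and T.~Koerber \cite{EK} have proved a counterpart for limits of isoperimetric surfaces in dimensions up to seven. So the natural variational constructions of noncompact minimal surfaces can fail even in manifolds that are very close to Euclidean space. This leaves a more basic question.

\begin{ques}\label{question}
Does every complete Riemannian 3-manifold contain a complete embedded minimal surface?
\end{ques}

The answer is known to be affirmative if $M$ is closed \cite{Pitts}, if $(M,g)$ has finite volume \cite{CL}, and if $(M,g)$ is asymptotically flat \cite{CK}. To our knowledge, the question has been open for general metrics on $\mathbb{R}^3$, even for those of positive sectional curvature.

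We call a surface \emph{embedded} if it is injectively immersed, and \emph{properly embedded} in an open set $U$ if, in addition, its inclusion into $U$ is proper. The two-sided cover of a surface is the surface itself if it is two-sided and its unit normal bundle otherwise. A minimal surface is called \emph{stable} if, on its two-sided cover,
\begin{equation}\label{stability}
\int (|h|^2+Ric(\nu,\nu))\,f^2\,\mathrm{d}\mu\leq\int|\nabla f|^2\,\mathrm{d}\mu
\end{equation}
for all $f$ with compact support. Here, $\nu$ is a unit normal and $h$ is the second fundamental form. A surface has \emph{genus zero} if each of its compact connected subdomains embeds into $S^2$. The results from the literature that we rely on are stated in Appendix \ref{lamination appendix} and Appendix \ref{compact appendix}.

Our first theorem answers Question \ref{question}.

\begin{thm}\label{existence}
Every complete Riemannian 3-manifold contains a complete embedded minimal surface that is properly embedded or stable. In particular, it carries a nonempty minimal lamination.
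\end{thm}

For orientable $M$, this is a consequence of the following result, which says that the failure of the variational constructions forces an abundance of unstable minimal surfaces.

\begin{thm}\label{trichotomy}
Let $(M,g)$ be orientable. At least one of the following holds.
\begin{enumerate}
\item[(i)] There is a properly embedded minimal surface of finite area.
\item[(ii)] There is a complete embedded stable minimal surface.
\item[(iii)] Any three points of $M$ lie on a connected, noncompact, properly embedded minimal surface of genus zero. Moreover, every 2-plane in $TM$ is tangent to such a surface.
\end{enumerate}
\end{thm}

Closed surfaces are allowed in (i) and (ii). A mild condition at infinity determines the topology of the surfaces in (iii).

\begin{thm}\label{planes}
Let $(M,g)$ be orientable and noncompact. Suppose that there is a proper smooth function $\rho:M\to[0,\infty)$ such that every sufficiently large $c$ is a regular value and $\{\rho\leq c\}$ has strictly mean-convex boundary. If $(M,g)$ contains no complete embedded stable minimal surface, then any three points lie on a properly embedded minimal plane.
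\end{thm}

Curvature conditions restrict alternative (ii), and we obtain the following.

\begin{coro}\label{scalar}
Every complete 3-manifold with positive scalar curvature contains a properly embedded minimal surface.
\end{coro}

\begin{coro}\label{ricci}
In a complete noncompact 3-manifold with positive Ricci curvature, any three points lie on a connected properly embedded minimal surface of genus zero. If the sectional curvature is positive, this surface can be chosen to be a plane.
\end{coro}

\begin{rema}\label{index remark}
The surface in Theorem \ref{existence} cannot in general be chosen to have finite Morse index. Consider $\mathbb{R}\times S^2$ with the metric $dt^2+(2+\varepsilon\tanh t)^2\,g_{S^2}$, where $\varepsilon>0$ is small. By the maximum principle, there are no closed minimal surfaces. The scalar curvature has a positive lower bound, so stable geodesic disks have bounded radius \cite{GL}. Hence every complete two-sided minimal surface has infinite index.
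\end{rema}

\begin{rema}
We do not prove that the surface in Theorem \ref{existence} can always be chosen to be proper. The only case left undecided is the one where (ii) is the sole alternative of Theorem \ref{trichotomy} that holds. Our arguments are specific to dimension three.
\end{rema}

\subsection*{Outline of our arguments}
Assume that neither (i) nor (ii) holds. O.~Chodosh and D.~Ketover \cite{CK} had the idea of preventing drift by using degree theory, in place of minimization, to find large minimal disks through a given point. They use asymptotic flatness twice: it supplies large mean-convex balls in which degree theory applies, and it controls the area of the disks. In general, $M$ is not exhausted by balls, large mean-convex domains need not exist, and there is no monotonicity formula on large scales. We replace both uses of asymptotic flatness by the absence of surfaces as in (i) and (ii).

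In Section \ref{ball section}, we show that every compact subset of $M$ can be placed isometrically in an \emph{abstract} mean-convex 3-ball without closed minimal surfaces. Since (i) fails, a min-max argument places it in a region that is swept out by mean curvature flow. We fill in the inner boundary of this region with small Euclidean handlebodies. The result is a mean-convex handlebody. Since (ii) fails, its least area meridian disks avoid the given compact set, and we cut along them.

In Section \ref{degree section}, we find a minimal disk through any three points of such a ball. These disks come without bounds for their area or index. The required compactness is established in Section \ref{compactness section}, where we show that every way in which a sequence of minimal surfaces of genus zero can degenerate produces a complete stable minimal surface. The possible degenerations are the pinching of necks, the formation of helicoids, and the accumulation of sheets. For helicoids, we use the theory of T.~Colding and W.~Minicozzi \cite{CM}. The limit that arises has punctures, and stability of its universal cover does not suffice to fill them in. We show in Section \ref{stable section} that the limit itself is stable, using that the monodromy of the approximating sheets is abelian.

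\subsection*{Outline of related results}
For geodesics in complete planes, the analog of Question \ref{question} was settled by V.~Bangert \cite{Bangert}. In asymptotically flat 3-manifolds without closed minimal surfaces, there is a properly embedded minimal plane through every point by \cite{CK}, and through any three points or tangent to any 2-plane by the work of L.~Mazet and H.~Rosenberg \cite{MaRo}. In higher dimensions, asymptotically flat manifolds do contain area-minimizing hypersurfaces; see \cite{EK,HSY} and the references therein.

Minimal hypersurfaces of finite area in noncompact manifolds have been studied by M.~Gromov \cite{Gromov}, R.~Montezuma \cite{Montezuma}, G.~Chambers and Y.~Liokumovich \cite{CL}, and A.~Song \cite{Song}. It is shown in \cite{Gromov,Song} that, in their absence, compact sets are swept out by mean-convex hypersurfaces. Proposition \ref{admissible} is a variant of this dichotomy, which we prove in the form that we need. The contribution of this paper is to find minimal surfaces on the mean-convex side of the dichotomy.

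Lemma \ref{multiplicity} is related to the stability of limit leaves due to W.~Meeks, J.~P\'erez, and A.~Ros \cite{MPR1} and to the study of lifts of commutators by J.~Bernstein and G.~Tinaglia \cite{BT}. Stable surfaces placed between the two sides of a neck, as in Lemma \ref{no necks}, are a standard tool in the theory of planar domains in $\mathbb{R}^3$; see \cite[Part III]{CM}.

\section{Stable limits of minimal surfaces}\label{stable section}

This section provides three ways of producing stable minimal surfaces. We say that open sets $U_k$ \emph{exhaust} an open set $U\subset M$ if each compact subset of $U$ is contained in $U_k$ for all large $k$. Properly embedded surfaces may be disconnected.

Let $\Sigma_k$ be minimal surfaces that are properly embedded in open sets exhausting $U$ and that converge in $U$ to a minimal lamination $\mathcal{L}$; see Appendix \ref{lamination appendix}. We call a point $x$ of a leaf $L$ \emph{simple} if some geodesic segment centered at $x$ and normal to $L$ meets $\Sigma_k$ in exactly one point for all large $k$.

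\begin{lem}\label{multiplicity}
Let $L$ be a leaf of $\mathcal{L}$ and $x\in L$. If $x$ is simple, then every compact domain in $L$ is the smooth limit of normal graphs over it that are contained in $\Sigma_k$. If $x$ is not simple, then $L$ is stable.
\end{lem}

\begin{proof}
Let $I$ be a short normal segment centered at $x$. For large $k$, it is transverse to $\Sigma_k$, so $I\cap\Sigma_k$ is finite. Given a path in $L$ that starts at $x$, there is a neighborhood of $x$ in $I$ such that, for large $k$, the path lifts along normal geodesics to $\Sigma_k$ from each point of $\Sigma_k$ in this neighborhood. If the initial points converge to $x$, then the lifts converge to the path. The same is true of homotopies. If $x$ is simple, then the lift of each given loop is closed for large $k$. This gives the first assertion.

Suppose that $x$ is not simple. Along a subsequence, there are distinct points $x_k,\,x_k'\in I\cap\Sigma_k$ that converge to $x$. Let $A$ be a compact connected domain in the two-sided cover of $L$ that contains a point above $x$, which we use as base point. We number the points of $I\cap\Sigma_k$ consecutively in the direction of $\nu$.

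Let $\gamma$ be a loop in $A$. Since $\Sigma_k$ is embedded, lifting $\gamma$ preserves the order of the points of $I\cap \Sigma_k$ near $x$. It also takes consecutive points to consecutive points, because a point between their images could be lifted backwards. Lifting $\gamma$ therefore shifts the numbering by an integer $n_k(\gamma)$. For any two given loops and all large $k$,
$$
n_k(\gamma\,\gamma')=n_k(\gamma)+n_k(\gamma').
$$
In particular, the lifts of a given product of commutators are closed for large $k$.

Let $\hat A\to A$ be the cover corresponding to the commutator subgroup of $\pi_1(A)$. We have shown that, over each compact domain in $\hat A$ and for large $k$, the sheets of $\Sigma_k$ through $x_k$ and $x_k'$ are graphs of single-valued functions $u_k$ and $u_k'$. These functions converge smoothly to zero and we may assume that $u_k<u_k'$. By the Harnack inequality, the differences $u_k'-u_k$, normalized at the base point, subconverge to a positive Jacobi field in the interior of $\hat A$. Hence \eqref{stability} holds there; see \cite{FCS}.

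Let $b$ be the first Betti number of $A$. Integrating closed one-forms that represent a basis of $H^1(A;\mathbb{Z})$, we obtain a proper map $\theta:\hat A\to\mathbb{R}^b$ with bounded differential that intertwines deck transformations with integer translations. Let $f$ have compact support in the interior of $A$ and let $0\neq\eta\in C^\infty_c(\mathbb{R}^b)$. We apply \eqref{stability} on $\hat A$ to $f\,\eta(\theta/\lambda)$, multiply by $\lambda^{-b}$, and let $\lambda\to\infty$. The terms that contain derivatives of $\eta$ tend to zero. The sums over the deck group are Riemann sums for a fixed positive multiple of $\int\eta^2$. We obtain \eqref{stability} for $f$ on $A$.
\end{proof}

\begin{lem}\label{stable limit}
Let $U=M$, or let $U=M\setminus\{q\}$ where $q\in M$. Let $\Gamma_k$ be stable minimal surfaces that are properly embedded in open sets exhausting $U$ and that all meet a fixed compact subset of $U$. Then $(M,g)$ contains a complete embedded stable minimal surface.
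\end{lem}

\begin{proof}
By Lemma \ref{schoen estimate}, a subsequence converges to a nonempty minimal lamination $\mathcal{L}$ of $U$. In either case of Lemma \ref{multiplicity}, its leaves are stable. If $U=M$, they are complete. If $U=M\setminus\{q\}$, then Lemma \ref{schoen estimate} also shows that $|h|\,\dist(\,\cdot\,,q)$ is bounded on $\mathcal{L}$ near $q$. By Lemma \ref{removable}, the closure of $\mathcal{L}$ is a minimal lamination of $M$. Its leaves are complete. They are stable because a point in a surface has zero capacity.
\end{proof}

\begin{lem}\label{barrier}
Let $\Sigma$ be a minimal surface that is properly embedded in an open set $U\subset M$. Let $\alpha\subset U$ be a compact arc that meets two different components of $\Sigma$, and let $V\Subset U$ be an open set that contains $\alpha$. There is a stable minimal surface that is properly embedded in $V$ and meets $\alpha$.
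\end{lem}

\begin{proof}
After shortening $\alpha$, only its endpoints lie on $\Sigma$, and they lie on different components. We cut $U$ open along $\Sigma$ and let $W$ be the piece that contains $\alpha$. The endpoints of $\alpha$ lie on different components $T_1$ and $T_2$ of the minimal boundary $\partial W$. We attach collars to $\partial W$ and extend the metric smoothly.

In the part of this manifold that lies over $V$, we minimize perimeter among all sets that contain the collar of $T_1$ and are disjoint from the other collars. No condition is imposed along $\partial V$. By Lemma \ref{obstacle}, the boundary of a minimizer is of class $C^{1,1}$. Its mean curvature vanishes almost everywhere since $\partial W$ is minimal, so it is a smooth minimal surface. By the strong maximum principle, each of its components is either disjoint from $\partial W$ or contained in $\partial W$. Each component is two-sided and minimizes area with respect to variations to at least one side. It is therefore stable. Some component meets $\alpha$, and its image in $V$ is as asserted.
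\end{proof}

\section{Compactness of minimal surfaces of genus zero}\label{compactness section}

Our standing hypothesis in this section is that $(M,g)$ contains no complete embedded stable minimal surface. Let $\Sigma_k$ be minimal surfaces of genus zero that are properly embedded in open sets $U_k$ exhausting $M$ and that all meet a fixed compact set.

\begin{prop}\label{compactness}
A subsequence of $\Sigma_k$ converges locally smoothly, with multiplicity one, to a connected properly embedded minimal surface of genus zero.
\end{prop}

We begin by ruling out small necks.

\begin{lem}\label{no necks}
For every $q\in M$, there is an arbitrarily small $r>0$ such that the components of $B_r(q)\cap\Sigma_k$ are disks for all large $k$.
\end{lem}

\begin{proof}
Fix $r_0>0$ such that $\dist(\,\cdot\,,q)^2$ is smooth and strictly convex on $B_{2\,r_0}(q)$. Suppose that the assertion fails. Along a subsequence, there are $r_k\to0$, components $P_k$ of $B_{r_k}(q)\cap\Sigma_k$, and simple closed curves $\gamma_k\subset P_k$ that are not contractible in $P_k$.

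Since $\Sigma_k$ has genus zero, $\gamma_k$ divides the component of $\Sigma_k$ that contains it into two parts. Suppose that one of them lies in $B_{r_0}(q)$. Its closure is then a compact surface of genus zero with boundary $\gamma_k$, that is, a disk. By the maximum principle, this disk lies in $B_{r_k}(q)$ and hence in $P_k$, contrary to the choice of $\gamma_k$. So both parts meet the sphere $\partial B_{r_0}(q)$.

It follows that some arc in $\partial B_{r_0}(q)$ meets two different components of $\Sigma_k\setminus\bar B_{r_k}(q)$. We apply Lemma \ref{barrier} in $U_k\setminus\bar B_{r_k}(q)$. This yields stable minimal surfaces that meet $\partial B_{r_0}(q)$ and are properly embedded in open sets exhausting $M\setminus\{q\}$. By Lemma \ref{stable limit}, this contradicts the standing hypothesis.
\end{proof}

We can now apply Lemma \ref{CM lemma}. We pass to the subsequence that it provides and let $S$, $\mathcal{L}$, and $D_q$, where $q\in S$, be the singular set, the lamination of $M\setminus S$, and the disks described there.

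\begin{lem}\label{no helicoids}
The set $S$ is empty.
\end{lem}

\begin{proof}
By Lemma \ref{multiplicity}, for each $q\in S$, the leaf that contains $D_q\setminus\{q\}$ is stable. Since points have zero capacity, $D_q$ is stable as well.

Suppose that there is $q_0\in S$. Let $L$ be the leaf that contains $D_{q_0}\setminus\{q_0\}$ and let
$$
\hat L=L\cup\{q\in S:D_q\setminus\{q\}\subset L\}.
$$
With the disks $D_q$ as additional charts, $\hat L$ is an embedded minimal surface in which the added points form a discrete set. Hence $\hat L$ is stable. We obtain a contradiction by showing that it is complete.

If it is not, there is a divergent path $c:[0,1)\to\hat L$ of finite length. We may perturb $c$ so that it lies in $L$. It converges in $M$ to a point $q$. If $q\notin S$, then the tail of $c$ lies in a single plaque of a lamination chart at $q$, and $c$ converges in $L$. Thus $q\in S$.

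We first describe the disks $D_{q'}$ for $q'\in S$ near $q$. By Lemma \ref{schoen estimate} and the uniform size of these disks, their curvature is uniformly bounded near $q$. They do not cross $D_q$ transversely, so $T_{q'}D_{q'}\to T_qD_q$ as $q'\to q$. Choose normal coordinates $(y,z)\in\mathbb{R}^2\times\mathbb{R}$ at $q$ in which $T_qD_q$ is horizontal, and let $V=\{|y|<r,\,|z|<r\}$ with $r>0$ small. For every $q'\in S$ sufficiently close to $q$, the disk $D_{q'}$ contains a graph $G_{q'}\subset V$ over $\{|y|<r\}$ that passes through $q'$. If two such graphs meet outside of $S$, they agree near that point and hence everywhere. Since $G_{q'}\cap S=\{q'\}$, the graphs are pairwise disjoint.

Let $L'$ be the component of $V\cap L$, in the topology of $L$, that contains the tail of $c$. The set $L'\cap G_{q'}$ is open and closed in $L'$. If it is nonempty, then $L'\subset G_{q'}$, so that $q'=q$ and $c$ converges in $\hat L$. Therefore $L'$ is disjoint from all of the graphs. Among any three of them, the middle one separates the other two in $V$. Since $L'$ is connected, its closure contains at most two of the points $q'$. Consequently, there is $s>0$ such that $B_{2\,s}(q)\subset V$ and $q$ is the only point of $S\cap B_{2\,s}(q)$ in the closure of $L'$.

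For $x\in L'\cap B_s(q)$, the closed intrinsic ball in $L'$ of radius $\dist(x,q)/2$ about $x$ is thus compact. By Lemma \ref{schoen estimate}, $|h|\,\dist(\,\cdot\,,q)$ is bounded on $L'\cap B_s(q)$. The closure of $L'\cup (G_q\setminus\{q\})$ in $B_s(q)\setminus\{q\}$ is disjoint from $S$. It is a minimal lamination of this punctured ball, made up of pieces of leaves of $\mathcal L$, and $|h|\,\dist(\,\cdot\,,q)$ is bounded on it. By Lemma \ref{removable}, it extends across $q$. In a chart for the extension, the tail of $c$ lies in the plaque through $q$, and this plaque is part of $G_q$. This contradicts $L'\cap G_q=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compactness}]
By Lemma \ref{no helicoids}, $\Sigma_k$ converges to a nonempty minimal lamination $\mathcal{L}$ of $M$. Its leaves are complete, so none of them is stable. By Lemma \ref{multiplicity}, every point of $\mathcal{L}$ is simple. It follows that, near each of its points, $\mathcal{L}$ consists of a single plaque and $\Sigma_k$ is a single graph over this plaque for large $k$. Since $\mathcal{L}$ is closed, it is a properly embedded minimal surface $\Sigma$, and the convergence is locally smooth with multiplicity one. Compact domains in $\Sigma$ embed into $\Sigma_k$ for large $k$, so $\Sigma$ has genus zero. If $\Sigma$ were disconnected, Lemma \ref{barrier} and Lemma \ref{stable limit} would produce a complete embedded stable minimal surface.
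\end{proof}

\section{Construction of mean-convex balls}\label{ball section}

Throughout this section, $M$ is orientable. We call a compact connected orientable Riemannian 3-manifold $X$ \emph{admissible} if $\partial X$ is nonempty and strictly mean-convex and if $X$ contains no closed embedded minimal surface. We say that $X$ \emph{contains} a compact set $K\subset M$ if a neighborhood of $K$ in $(M,g)$ is identified with an open subset of the interior of $X$ by a Riemannian isometry.

\begin{prop}\label{admissible}
Suppose that $(M,g)$ contains no properly embedded minimal surface of finite area. Then every compact set $K_0\subset M$ is contained in an admissible manifold.
\end{prop}

\begin{proof}
By Lemma \ref{minmax}, $M$ is not compact. Let $K\subset M$ be a compact connected smooth domain with $K_0$ in its interior, and let $K'$ be a compact neighborhood of $K$. The sublevel sets of a Morse function give an $L^1$-continuous path of subsets of $K$ from $\emptyset$ to $K$ whose perimeters are bounded by some number $\Lambda$. We call a closed connected embedded minimal surface \emph{small} if its index is at most one and its two-sided cover has area at most $4\,\Lambda+2$.

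\emph{Step 1: a region without small surfaces.} We claim that there is a closed connected orientable Riemannian 3-manifold $(Y,g_0)$ that contains $K'$ such that, for every metric close to $g_0$, no small surface meets $K'$. Indeed, consider the doubles of the domains of a smooth exhaustion of $M$, with metrics that extend $g$. If none of these had the asserted property, Lemma \ref{sharp} would produce a properly embedded minimal surface of finite area in $(M,g)$.

Let $\tilde g$ be a bumpy metric close to $g_0$. Let $g'=\chi\,g_0+(1-\chi)\,\tilde g$, where $\chi$ is a fixed cut-off function that equals one near $K$ and is supported in $K'$. The small surfaces of $g'$ avoid $K'$, so they are small surfaces of $\tilde g$. By Lemma \ref{sharp}, there are finitely many of them and their two-sided covers have no nontrivial Jacobi fields. From now on, we use the metric $g'$, which agrees with $g$ near $K$.

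Cut $Y$ along a maximal disjoint collection of small surfaces and let $N$ be the piece that contains $K$. The boundary of $N$ is minimal and possibly empty. Its stable components are strictly stable. By maximality,
\begin{equation}\label{no small}
\text{the interior of $N$ contains no small surface.}
\end{equation}
We attach collars to $N$ and measure the perimeter $P(E)$ of a set $E\subset N$ in the enlarged manifold, so that boundary that lies on $\partial N$ is counted.

\emph{Step 2: interpolation.} There is $\delta>0$ such that any two sets $E,\,F\subset N$ with $P(E),\,P(F)\leq\Lambda$ and $|E\,\triangle\,F|<\delta$ are joined by an $L^1$-continuous path of subsets of $N$ with perimeter at most $2\,\Lambda+1$.

To see this, cover $N$ by balls $B_r(x_1),\ldots,B_r(x_J)$, with $r$ so small that the concentric spheres of radius at most $2\,r$ are smooth and have area at most $1/2$. Let $\delta=r/(2\,J)$. By the coarea formula, there are $r_j\in(r,2\,r)$ such that $\partial B_{r_j}(x_j)$ meets $E\,\triangle\,F$ in area at most $\delta/r$. Let $O_t$ be the continuous increasing family of open sets obtained by growing the balls $B_{r_j}(x_j)$ from their centers, one after the other. Then $(F\cap O_t)\cup(E\setminus O_t)$ is a path from $E$ to $F$ with perimeter at most
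$$
P(E)+P(F)+J\,\delta/r+1/2\leq2\,\Lambda+1.
$$

\emph{Step 3: a mean-convex domain.} Let $\mathcal{A}$ be the class of sets $E$ with $K\subset E\subset N$ and $P(E)\leq\Lambda$. It is compact in $L^1$. Let $\mathcal{C}\subset\mathcal{A}$ consist of the sets that can be reached from $K$ by a finite chain in $\mathcal{A}$ whose consecutive members differ by a set of volume less than $\delta$. Then $\mathcal{C}$ is open and closed in $\mathcal{A}$. Let $E$ minimize perimeter in $\mathcal{C}$. It follows that
\begin{equation}\label{local minimizer}
P(E)\leq P(F)\qquad\text{whenever }K\subset F\subset N\text{ and }|E\,\triangle\,F|<\delta.
\end{equation}

Suppose that $E=N$. By \eqref{local minimizer}, $\partial N$ is empty or stable, and in the latter case it is strictly stable. By Step 2, there is a continuous path from $\emptyset$ to $N$ with perimeter at most $2\,\Lambda+1$. Lemma \ref{minmax} gives a small surface in the interior of $N$, contrary to \eqref{no small}. Thus $E\neq N$.

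By Lemma \ref{obstacle}, $E$ is a compact domain with $C^{1,1}$-boundary. We replace $E$ by its component that contains $K$. Away from $K$, the boundary $\partial E$ is a smooth minimal surface. By the strong maximum principle, a component of $\partial E$ that touches $\partial N$ is a component of $\partial N$. Hence $\partial_+E=\partial E\setminus\partial N$ is a closed surface, and it is nonempty since $E\neq N$. By \eqref{local minimizer}, its mean curvature is nonnegative. A minimal component of $\partial_+E$ would be stable, again by \eqref{local minimizer}, and hence small. By \eqref{no small}, there is no such component. Using the last part of Lemma \ref{obstacle}, we shrink $E$ slightly so that $\partial_+E$ is smooth and strictly mean-convex, $|\partial_+E|\leq\Lambda$, and $K_0$ lies in the interior of $E$.

\emph{Step 4: sweeping out.} Let $E_t$, where $t\geq0$, be the decreasing compact sets obtained by moving $\partial_+E$ by level set flow, as in Lemma \ref{flow}. The relative boundary of $E_\infty=\bigcap_{t\geq 0}E_t$ in $E$ consists of stable minimal surfaces whose two-sided covers have area at most $\Lambda$. By \eqref{no small} and the strong maximum principle, these are components of $\partial N$. Since $E\setminus\partial N$ is connected and not contained in $E_\infty$, we conclude that
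$$
E_\infty=E\cap\partial N
$$
and that the components of this surface are strictly stable. If there are none, then $E$ is admissible and the proof is complete.

\emph{Step 5: filling in.} Let $T$ be a component of $E\cap\partial N$. The graphs of small multiples of the first eigenfunction of its stability operator foliate a collar $T\times[0,\varepsilon]\subset E$ that is disjoint from $K$ and from $\partial_+E$. We parametrize this collar by the orthogonal trajectories of the foliation. Then
\begin{equation}\label{collar}
g'=\varphi^2\,ds^2+\gamma_s\qquad\text{where}\qquad\partial_s\,\mathrm{d}\mu_{\gamma_s}>0\text{ for }s>0.
\end{equation}
We choose these collars to be disjoint. There is a time $t_0$ such that $E_{t_0}$ lies in the union of the sets $T\times[0,\varepsilon)$. There is $\eta>0$ such that, up to time $t_0$, the flow does not meet any of the sets $T\times[0,2\,\eta]$.

The surface $T$ is orientable. Let $Q_T\subset\mathbb{R}^3$ be a handlebody with strictly mean-convex boundary diffeomorphic to $T$; see \cite{LM}. We scale $Q_T$ down until the area form of $\partial Q_T$ is pointwise less than $\mathrm{d}\mu_{\gamma_0}$, and we attach $Q_T$ to $E$ along $T$. We then change $\varphi$ and $\gamma_s$ for $s<\eta$ so that the new metric continues the Euclidean metric of $Q_T$ smoothly and so that $\partial_s\,\mathrm{d}\mu_{\gamma_s}>0$ for all $s\geq0$. This is possible because a metric on a surface is determined by its area form and its conformal class. We interpolate the area forms monotonically, and we interpolate $\varphi$ and the conformal classes arbitrarily.

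Let $X$ be the manifold obtained by doing this for each $T$. It is orientable, contains $K_0$, and has strictly mean-convex boundary $\partial_+E$. Suppose that $Z\subset X$ is a closed connected minimal surface. The flow of $\partial_+E$ up to time $t_0$ is unaffected by the modification and avoids $Z$. Therefore $Z\subset Q_T\cup(T\times[0,\varepsilon))$ for some $T$. The leaves $T\times\{s\}$ are strictly mean-convex, so the maximum principle gives $Z\subset Q_T\subset\mathbb{R}^3$. This is impossible. Hence $X$ is admissible.
\end{proof}

The next lemma passes from admissible manifolds to admissible balls.

\begin{lem}\label{ball}
Suppose that $(M,g)$ contains no complete embedded stable minimal surface. Let $X_k$ be admissible manifolds that contain compact sets $K_k\subset M$ whose interiors exhaust $M$. Given $K\subset M$ compact, for all large $k$ there is an admissible 3-ball $B\subset X_k$ that contains $K$.
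\end{lem}

\begin{proof}
By Lemma \ref{handlebody}, $X_k$ is a handlebody, and finitely many disjoint stable minimal disks cut it into a ball. Their intersections with the interior of $K_k$ are properly embedded there. By Lemma \ref{stable limit}, these disks avoid $K$ for large $k$.

Let $D$ be one of the disks, extended slightly across $\partial X_k$. Let $y$ be a function on $D$ without critical points and let $\phi=e^{\lambda\,y}$. For large $\lambda$,
$$
\Delta\phi+(|h|^2+Ric(\nu,\nu))\,\phi>0.
$$
For small $s>0$, the mean curvature vectors of the normal graphs of $\pm s\,\phi$ in $X_k$ therefore point strictly away from the thin slab between them. We remove these slabs from $X_k$. What remains is a ball that contains $K$ and has strictly mean-convex faces. The faces meet at angles less than $\pi$, because the disks are transverse to $\partial X_k$. Rounding off such edges preserves strict mean-convexity. The resulting ball is a subset of $X_k$ and so contains no closed embedded minimal surface.
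\end{proof}

\section{Minimal disks through three points}\label{degree section}

Here, $B$ is an admissible 3-ball. The following proposition is a version of the degree arguments in \cite{CK,MaRo} that makes no reference to the Euclidean geometry at infinity.

\begin{prop}\label{three points}
Any three interior points $p_1,\,p_2,\,p_3$ of $B$ lie on a compact embedded minimal disk $D\subset B$ with $\partial D\subset\partial B$.
\end{prop}

\begin{proof}
We identify $\partial B$ with the unit sphere $S^2\subset\mathbb{R}^3$ by a diffeomorphism. Given $\varepsilon>0$, let
$$
\mathcal{P}=\big(S^2\times[-1+\varepsilon,1-\varepsilon]\big)/\big((e,t)\sim(-e,-t)\big).
$$
To $y=[e,t]\in\mathcal{P}$, we associate the circle $\gamma_y=\{x\in S^2:x\cdot e=t\}$. We use cohomology with coefficients in $\mathbb{Z}_2$. The choice of a component of $\partial B\setminus\gamma_y$ defines a double cover of $\mathcal{P}$ and hence a class $w\in H^1(\mathcal{P})$. The manifold $\mathcal{P}$ is $\mathbb{RP}^3$ with an open ball removed, and $w\neq0$. Thus $w$ is the image of a class $\bar w\in H^1(\mathcal{P},\partial\mathcal{P})$ such that $\bar w^3$ generates $H^3(\mathcal{P},\partial\mathcal{P})$.

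The circles $\gamma_y$ with $y\in\partial\mathcal{P}$ are short if $\varepsilon$ is small. By Lemma \ref{degree}, minimal disks bounded by short curves have small area. By the monotonicity formula, we can fix $\varepsilon$ such that a minimal disk bounded by a curve close to one of these circles contains none of the points $p_j$.

By Lemma \ref{degree}, after moving all the circles by a diffeomorphism of $\partial B$ that is close to the identity,
$$
\mathcal{Z}=\{(y,D):y\in\mathcal{P}\text{ and $D\subset B$ is an embedded minimal disk with }\partial D=\gamma_y\}
$$
is a compact 3-manifold with boundary, and the projection $\pi:(\mathcal{Z},\partial\mathcal{Z})\to(\mathcal{P},\partial\mathcal{P})$ has odd degree. Hence
\begin{equation}\label{cube}
(\pi^*\bar w)^3\neq0\qquad\text{in }H^3(\mathcal{Z},\partial\mathcal{Z}).
\end{equation}

Let $\mathcal{Z}_j=\{(y,D)\in\mathcal{Z}:p_j\notin D\}$. These sets are open and contain $\partial\mathcal{Z}$. Each disk $D$ divides $B$ into two components, which correspond to the two components of $\partial B\setminus\partial D$. Choosing the one that contains $p_j$ trivializes the double cover over $\mathcal{Z}_j$. So $\pi^*w$ is the image of a class $w_j\in H^1(\mathcal{Z},\mathcal{Z}_j)$.

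Suppose that no disk contains all three points. Then the sets $\mathcal{Z}_j$ cover $\mathcal{Z}$ and
$$
w_1\,w_2\,w_3\in H^3(\mathcal{Z},\mathcal{Z})=0.
$$
The images $\bar w_j\in H^1(\mathcal{Z},\partial\mathcal{Z})$ of the classes $w_j$ therefore satisfy $\bar w_1\,\bar w_2\,\bar w_3=0$. A product of two or more classes in $H^*(\mathcal{Z},\partial\mathcal{Z})$ does not change when one factor is replaced by a class with the same image in $H^*(\mathcal{Z})$. Replacing each $\bar w_j$ in turn by $\pi^*\bar w$, we arrive at a contradiction with \eqref{cube}.
\end{proof}

\section{Proof of Theorem \ref{existence}, Theorem \ref{trichotomy}, and Theorem \ref{planes}}

\begin{proof}[Proof of Theorem \ref{trichotomy}]
Assume that neither (i) nor (ii) holds and let $p_1,\,p_2,\,p_3\in M$. Let $K_k\subset M$ be compact sets whose interiors $U_k$ contain these points and exhaust $M$. By Proposition \ref{admissible} and Lemma \ref{ball}, each $K_k$ is contained in an admissible ball $B_k$. By Proposition \ref{three points}, there is an embedded minimal disk $D_k\subset B_k$ through the three points with $\partial D_k\subset\partial B_k$.

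The surfaces $\Sigma_k=U_k\cap D_k$ have genus zero, are minimal with respect to $g$, and are properly embedded in $U_k$. By Proposition \ref{compactness}, a subsequence converges to a connected properly embedded minimal surface $\Sigma\subset M$ of genus zero. It contains the three points. It is noncompact because (i) fails.

Given $p\in M$ and orthonormal $e_1,\,e_2\in T_pM$, we choose $D_k$ through $p$, $\exp_p(e_1/k)$, and $\exp_p(e_2/k)$ instead. Since the convergence is smooth with multiplicity one, $e_1$ and $e_2$ are tangent to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
If $M$ is orientable, the existence of the surface follows from Theorem \ref{trichotomy}.

If $M$ is not orientable, let $\alpha$ be an orientation-reversing loop and let $\Omega_k\supset\alpha$ be compact smooth domains whose interiors exhaust $M$. We minimize area among the relative cycles modulo two in $(\Omega_k,\partial\Omega_k)$ that are dual to the first Stiefel--Whitney class. Each such cycle meets $\alpha$. In the interior of $\Omega_k$, a minimizer is locally an area-minimizing boundary. It is therefore a smooth embedded minimal surface with local bounds for area and curvature that do not depend on $k$; see \cite[Chapter 7]{Simon}. A subsequence converges to a properly embedded minimal surface that meets $\alpha$.

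Finally, a complete embedded stable minimal surface has locally bounded curvature by Lemma \ref{schoen estimate}, so its closure is a minimal lamination.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planes}]
For large $k$, let $X_k$ be the component of $\{\rho\leq k\}$ that contains a fixed point. If $X_k$ contained a closed minimal surface, then, by Lemma \ref{flow}, it would contain a stable one. So $X_k$ is admissible. Using Lemma \ref{ball}, we argue as in the proof of Theorem \ref{trichotomy}, with the difference that the balls $B_k$ and the disks $D_k$ now lie in $(M,g)$. We obtain a connected properly embedded minimal surface $\Sigma$ through the given points. It is noncompact since every $X_k$ is admissible.

Let $\gamma\subset\Sigma$ be a simple closed curve. It is the limit of simple closed curves $\gamma_k\subset D_k$, which bound disks $D_k'\subset D_k$. By the maximum principle, all $D_k'$ lie in a fixed sublevel set of $\rho$. For large $k$, they therefore lie in a tubular neighborhood of $\Sigma$. Projecting $D_k'$ to $\Sigma$ shows that $\gamma$ is contractible in $\Sigma$. Hence $\Sigma$ is a plane.
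\end{proof}

\section{Proof of Corollary \ref{scalar} and Corollary \ref{ricci}}

\begin{proof}[Proof of Corollary \ref{scalar}]
By Theorem \ref{existence}, it suffices to show that a connected, noncompact, complete embedded stable minimal surface $\Sigma$ is proper. By Lemma \ref{pogorelov}, the scalar curvature $R$ of $(M,g)$ is integrable on $\Sigma$. Since $R>0$, the part of $\Sigma$ in any compact subset of $M$ has finite area. Suppose that a divergent sequence in $\Sigma$ stays in a compact subset of $M$. By Lemma \ref{schoen estimate}, a subsequence consists of the centers of disjoint intrinsic disks of a fixed radius whose areas have a positive lower bound. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ricci}]
R.~Schoen and S.-T.~Yau \cite{SY} have shown that $M$ is diffeomorphic to $\mathbb{R}^3$ and that there is no complete two-sided stable minimal immersion into $(M,g)$. In particular, (ii) fails.

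Suppose that $\Sigma$ is a properly embedded minimal surface of finite area. For $\nu$ in the unit normal bundle $\hat\Sigma$, let $\ell(\nu)$ be the cut distance of the normal geodesic in direction $\nu$. Along this geodesic, the mean curvature of the parallel surfaces satisfies $H(0)=0$ and $H'<-H^2/2$. Hence $H$ is negative for positive times and tends to $-\infty$ in finite time. It follows that $\ell(\nu)<\infty$ and that the Jacobian of the normal exponential map is at most one up to distance $\ell(\nu)$. For $x\in\Sigma$, dominated convergence gives
$$
t^{-1}\,|B_t(x)|\leq\int_{\hat\Sigma}\min\{1,\ell/t\}\,\mathrm{d}\mu\to0\qquad\text{as }t\to\infty.
$$
This is impossible, since complete noncompact manifolds with nonnegative Ricci curvature have at least linear volume growth \cite{Yau}. So (i) fails as well, and the first assertion follows from Theorem \ref{trichotomy}.

If the sectional curvature is positive, there is a smooth strictly convex exhaustion function by \cite{GW}, and Theorem \ref{planes} applies.
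\end{proof}

\appendix

\section{Minimal laminations}\label{lamination appendix}

A minimal lamination of an open set $U\subset M$ is a relatively closed subset that is a disjoint union of connected embedded minimal surfaces, its leaves, and that is the product of a disk with a closed subset of an interval in suitable continuous charts. The disks in such a chart are called plaques. The leaves of a minimal lamination of $M$ are complete.

Minimal surfaces $\Sigma_k$ that are properly embedded in open sets exhausting $U$ converge in $U$ to a minimal lamination $\mathcal{L}$ if their curvature is locally uniformly bounded in $U$ and they converge to $\mathcal{L}$ as closed sets. If $x_k\in\Sigma_k$ converges to $x\in U$, then small intrinsic disks about $x_k$ converge smoothly to the corresponding disk in the leaf through $x$. Every such sequence with locally uniformly bounded curvature has a convergent subsequence; see \cite[Part IV, Appendix B]{CM}.

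\begin{lem}[\cite{Schoen}]\label{schoen estimate}
Given $K\subset M$ compact, there are $c,\,r_0>0$ with the following property. If $\Sigma$ is a stable minimal surface without boundary, $x\in K\cap\Sigma$, and the closed intrinsic ball of radius $r\leq r_0$ about $x$ is compact, then $|h|(x)\leq c/r$.
\end{lem}

\begin{lem}[\cite{MPR2}]\label{removable}
Let $\mathcal{L}$ be a minimal lamination of $B_r(q)\setminus\{q\}$ on which $|h|\,\dist(\,\cdot\,,q)$ is bounded near $q$. Then the closure of $\mathcal{L}$ in $B_r(q)$ is a minimal lamination of $B_r(q)$.
\end{lem}

\begin{lem}[\cite{CM}]\label{CM lemma}
Let $\Sigma_k$ be minimal surfaces that are properly embedded in open sets exhausting $M$. Suppose that every point of $M$ is the center of a convex ball that meets $\Sigma_k$ in a union of disks for all large $k$. Then there is a closed set $S\subset M$ such that a subsequence converges in $M\setminus S$ to a minimal lamination $\mathcal{L}$, and such that each $q\in S$ lies in the interior of a compact embedded minimal disk $D_q$ with the following properties.
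\begin{itemize}
\item[$\circ$] $D_q\cap S=\{q\}$.
\item[$\circ$] $D_q\setminus\{q\}$ is contained in a leaf of $\mathcal{L}$, and its points are not simple in the sense of Section \ref{stable section}.
\item[$\circ$] $\dist(q,\partial D_q)$ has a positive lower bound on each compact subset of $S$.
\end{itemize}
\end{lem}

This is the local structure theory of \cite[Part IV, \S I.1 and Appendix B]{CM}; see \cite{MeRo,White15,BT} for its use in Riemannian 3-manifolds. The set $S$ is where the curvature blows up. The punctured disk $D_q\setminus\{q\}$ is the limit of the multi-valued graphs in \cite[Part II, Theorem 0.2]{CM}, whose sheets collapse onto it. These graphs extend to a fixed fraction of the radius of a ball that meets $\Sigma_k$ in disks, which gives the third property. The first property is a consequence of the one-sided curvature estimate \cite[Part IV, Corollary 0.4]{CM}.

\begin{lem}\label{pogorelov}
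If $R\geq0$ and $\Sigma$ is a connected, noncompact, complete stable minimal surface, then $\int_\Sigma R\,\mathrm{d}\mu\leq4\,\pi$.
\end{lem}

\begin{proof}
This is the argument of A.~Pogorelov; see \cite[\S2]{MPR3}. We pass to the two-sided cover and denote its Gauss curvature by $\kappa$. Let $f=\max\{0,1-d/r\}$, where $d$ is the intrinsic distance to a point, and let $a(r)$ be the area of $\{d<r\}$. The Gauss--Bonnet theorem and the Fiala--Hartman inequality for the length of geodesic circles give $\int\kappa\,f^2\,\mathrm{d}\mu\leq2\,\pi-2\,r^{-2}\,a(r)$. By the Gauss equation and \eqref{stability},
$$
\frac12\int(R+|h|^2)\,f^2\,\mathrm{d}\mu\leq\int|\nabla f|^2+\kappa\,f^2\,\mathrm{d}\mu\leq2\,\pi.
$$
Now let $r\to\infty$.
\end{proof}

\section{Minimal surfaces in compact 3-manifolds}\label{compact appendix}

A metric on a closed 3-manifold is bumpy if no closed immersed minimal surface has a nontrivial Jacobi field. Bumpy metrics are dense in the smooth topology; see \cite{White17}.

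\begin{lem}[\cite{Sharp}]\label{sharp}
Let $\Sigma_k$ be properly embedded in open sets exhausting $M$ and minimal with respect to metrics that converge to $g$ locally smoothly. Suppose that the $\Sigma_k$ have bounded area and index and meet a fixed compact set. Then a subsequence converges, as varifolds and with multiplicity, to a nonempty properly embedded minimal surface of finite area. In a closed 3-manifold with a bumpy metric, there are only finitely many closed embedded minimal surfaces with given bounds for area and index.
\end{lem}

The first assertion is stated in \cite{Sharp} for closed ambient manifolds. Its proof is local.

\begin{lem}\label{minmax}
Let $N$ be a compact connected Riemannian 3-manifold whose boundary is empty or a strictly stable minimal surface. Suppose that there is an $L^1$-continuous path of subsets of $N$ from $\emptyset$ to $N$ whose perimeters, including the part on $\partial N$, are at most $W$. Then the interior of $N$ contains a closed connected embedded minimal surface with index at most one and area at most $W$.
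\end{lem}

This is the one-parameter min-max theorem \cite{Pitts} with the index estimate of \cite{MN}; see \cite[Appendix]{Song} for manifolds with boundary and \cite[\S5]{Zhou} for the discretization of $L^1$-continuous paths. That the min-max varifold can be chosen not to be supported on a strictly stable two-sided surface, such as $\partial N$, goes back to \cite{MN}.

\begin{lem}[{\cite[Theorem 1.3 and Lemma 5.6]{HI}}]\label{obstacle}
The boundary of a set that locally minimizes perimeter subject to a smooth obstacle is an embedded $C^{1,1}$-surface, which is smooth and minimal away from the obstacle. A closed connected $C^{1,1}$-surface with nonnegative mean curvature is either minimal, or it moves inwards under mean curvature flow and immediately becomes smooth and strictly mean-convex.
\end{lem}

\begin{lem}[{\cite[Theorem 11.1]{White00}}]\label{flow}
Let $E$ be a compact connected Riemannian 3-manifold whose boundary is the disjoint union of a nonempty strictly mean-convex surface $\partial_+E$ and a possibly empty minimal surface. The level set flow of $\partial_+E$ moves monotonically into $E$ and meets no closed minimal surface. Let $E_t$ be the compact set that it has not passed before time $t$. The relative boundary of $\bigcap_{t\geq0}E_t$ in $E$ is a possibly empty finite union of closed embedded stable minimal surfaces whose two-sided covers have area at most $|\partial_+E|$.
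\end{lem}

\begin{lem}[\cite{MSY,MY}]\label{handlebody}
An admissible manifold $X$ is a handlebody. Disjoint simple closed curves in $\partial X$ that are contractible in $X$ bound disjoint embedded disks of least area. These disks are stable and meet $\partial X$ transversely.
\end{lem}

\begin{lem}[\cite{White87,White89,White09,HW}]\label{degree}
Let $B$ be an admissible 3-ball. There is $c>0$ such that $|D|\leq c\,|\partial D|$ for every compact minimal surface $D\subset B$.

Let $\{\gamma_y\}_{y\in\mathcal{P}}$ be a smooth family of simple closed curves in $\partial B$, where $\mathcal{P}$ is a compact connected manifold with boundary. After moving all the curves by a suitable diffeomorphism of $\partial B$ arbitrarily close to the identity, the pairs $(y,D)$, where $D\subset B$ is an embedded minimal disk with $\partial D=\gamma_y$, form a compact manifold of the same dimension as $\mathcal{P}$. Its boundary consists of the pairs with $y\in\partial\mathcal{P}$, and its projection to $\mathcal{P}$ has odd degree.
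\end{lem}

\begin{proof}
The isoperimetric inequality is proved in \cite{White09}. By \cite{White87,White89} and, in the present generality, \cite{HW}, the map that sends an embedded minimal disk to its boundary curve in $\partial B$ is proper and Fredholm of index zero, and a generic curve bounds an odd number of such disks. By properness, a finite-dimensional space of vector fields on $\partial B$ spans the cokernel of the differential of this map at every disk bounded by some $\gamma_y$. By Sard's theorem, the time-one flow of a generic small vector field in this space makes both the family and its restriction to $\partial\mathcal{P}$ transverse to the boundary map.
\end{proof}

\end{document}
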